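\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\def\rr{\mathbb{R}}
\def\eps{\epsilon}
\def\dv{\operatorname{div}}
\def\tr{\operatorname{tr}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1:}}

\begin{document}

\title[Sharp Hardy-Sobolev inequalities on arbitrary domains]{Sharp Hardy-Sobolev inequalities on arbitrary domains of $\rr^3$ and the role of the mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every open set $\Omega\subset\rr^3$,
$$\int_\Omega|\nabla u|^2dx-\frac14\int_\Omega\frac{u^2}{\rho_\Omega^2}\,dx\geq S_3\Big(\int_\Omega u^6\,dx\Big)^{1/3},$$
where $S_3$ is the best Sobolev constant and $\rho_\Omega$ is an explicit M\"obius covariant substitute for the distance to the boundary. This solves, in dimension three, a problem of Benguria, Frank and Loss on general domains. In dimension $n\geq4$, no radius that increases with the domain and has the right value on round domains gives even a uniform Hardy inequality. For the distance itself, on a smooth bounded domain of $\rr^3$, we show that the sharp inequality holds up to an $L^2$ term if and only if the mean curvature is nonnegative, and that extremals exist otherwise. The main ingredients are a convexity property and a Schwarz-type lemma for Green's functions in four dimensions.
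\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega$ be an open subset of $\rr^n$, $n\geq3$, let $d$ be the distance to its complement, and let $S_n$ be the best constant in the Sobolev inequality on $\rr^n$. When $\Omega$ is a half-space, Maz'ya \cite{ma} proved that there exists $C>0$ such that
\begin{equation}\label{hsm}
\int_\Omega|\nabla u|^2dx-\frac14\int_\Omega\frac{u^2}{d^2}\,dx\geq C\Big(\int_\Omega|u|^{\frac{2n}{n-2}}dx\Big)^{\frac{n-2}{n}}\quad\hbox{for all }u\in C_c^\infty(\Omega).
\end{equation}
The best $C$ is smaller than $S_n$ and is achieved for $n\geq4$ (Tertikas-Tintarev \cite{tt}), while it equals $S_3$ for $n=3$ (Benguria-Frank-Loss \cite{bfl}). We are concerned with the way such best constants depend on the shape of $\Omega$. Throughout, $\Delta=\sum_i\partial_{ii}$, and the mean curvature $H$ is the sum of the principal curvatures, positive for a ball.

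For the Hardy-Sobolev inequality with weight $|x|^{-s}$ and $0\in\partial\Omega$, Ghoussoub and Robert \cite{gr} showed that extremals exist when $H(0)<0$ and $n\geq 4$. Sun and Wang \cite{sw} obtained extremals for the weight $d^{-s}$ when $H$ is negative somewhere. Bounding a best constant from below is a global problem, and less is known about it. Filippas, Maz'ya and Tertikas \cite{fmt} extended (\ref{hsm}) to smooth bounded convex domains. Frank and Loss \cite{fl} extended it to all domains, with Davies' mean distance in place of $d$ and with a constant that is uniform but is not claimed to be sharp. The sharp inequality is obtained in \cite{bfl} for balls, half-spaces and exteriors of balls, which we call \emph{round domains}. The authors of \cite{bfl} leave open its formulation for general domains, not necessarily convex. They suggest replacing $2d$ by a M\"obius covariant quantity, such as the harmonic or the hyperbolic radius.

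We use a different radius. Let $\mathcal S$ be the space of the functions
$$\ell(x)=a+b\cdot x+c|x|^2,\qquad\hbox{and set}\qquad Q(\ell)=|b|^2-4ac.$$
The round domains are the sets $\{\ell>0\}$ with $Q(\ell)=1$. On such a set $\ell=\delta+c\delta^2$, where $\delta$ is the distance to its boundary, a sphere of radius $1/(2|c|)$ or a hyperplane. We define
\begin{equation}\label{def:rho}
\rho_\Omega(x)=\inf\{\ell(x);\ \ell\in\mathcal S,\ Q(\ell)=1,\ \ell>0\hbox{ on }\Omega\},
\end{equation}
with $\inf\emptyset=+\infty$. This is the counterpart, for circumscribed round domains, of the construction of Kulkarni and Pinkall \cite{kp} with inscribed ones. We have $\rho_\Omega\geq d/2$, and $\rho_{\Phi(\Omega)}\circ\Phi=|\Phi'|\rho_\Omega$ for M\"obius maps $\Phi$. Our main result is the following.

\begin{thm}\label{th:main}
Let $\Omega$ be any open subset of $\rr^3$. Then for all $u\in C_c^\infty(\Omega)$,
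\begin{equation}\label{main}
\int_\Omega|\nabla u|^2dx-\frac14\int_\Omega\frac{u^2}{\rho_\Omega^2}\,dx\geq S_3\Big(\int_\Omega u^6dx\Big)^{1/3}.
\end{equation}
More generally, let $q\geq2$, $\mu>0$ and $0\leq W\in L^1_{loc}(\rr^3)$ be such that
\begin{equation}\label{hyp:W}
\int_{\rr^3}|\nabla\phi|^2dx\geq\mu\Big(\int_{\rr^3}W|\phi|^qdx\Big)^{2/q}\quad\hbox{for all }\phi\in C_c^\infty(\rr^3).
\end{equation}
Then the left-hand side of (\ref{main}) is at least $\mu(\int_\Omega W|u|^qdx)^{2/q}$.
\end{thm}

Thus the boundary term can be subtracted at no cost from each of the Hardy-Sobolev inequalities of $\rr^3$, which correspond to $W=|x-x_0|^{-s}$, $q=6-2s$ and $s\in[0,2]$. If every boundary point is touched by an exterior ball of radius $R$, then
\begin{equation}\label{ext}
\rho_\Omega\leq d+\frac{d^2}{2R}.
\end{equation}
This applies to every smooth bounded domain, whatever its topology, and shows that $1/4$ is then optimal as well. In the special case of a convex domain we have $\rho_\Omega\leq d$, and (\ref{main}) contains the three-dimensional case of a conjecture of \cite{tt} (see also \cite{bfl,fl}).

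Our second result shows that neither the dimension nor the radius can be chosen freely. We denote by $\mathfrak r_\Omega$ the harmonic radius \cite{bf}.

\begin{thm}\label{th:neg}
{\rm(i)} Let $n\geq4$ and $\eps>0$. There exist a smooth bounded domain $\Omega\subset\rr^n$ and $u\in C_c^\infty(\Omega)$ such that $\int_\Omega|\nabla u|^2dx<\eps\int_\Omega\rho_\Omega^{-2}u^2dx$.

{\rm(ii)} There exists a smooth bounded domain of $\rr^3$ on which (\ref{main}) fails if $2\rho_\Omega$ is replaced by $\mathfrak r_\Omega$.
\end{thm}

Any radius that increases with the domain and equals $\ell$ on each round domain $\{\ell>0\}$ is at most $\rho_\Omega$. Hence, among $n\geq3$, a radius of this kind giving the sharp inequality on all domains exists if and only if $n=3$. Half the harmonic radius and half the hyperbolic radius are of this kind. The hyperbolic radius does not exceed the harmonic one \cite{bf}, so both fail for every $n\geq 3$.

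We finally return to the distance. For a smooth bounded domain $\Omega\subset\rr^3$ and $a\in C^0(\overline\Omega)$, we let
$$E_a(u)=\int_\Omega\Big(|\nabla u|^2-\frac{u^2}{4d^2}+au^2\Big)dx,\qquad\mu_a(\Omega)=\inf_{u\in C_c^\infty(\Omega)\setminus\{0\}}\frac{E_a(u)}{\|u\|_6^2}.$$
Concentration at an interior point gives $\mu_a(\Omega)\leq S_3$. We say that $E_a$ is coercive if $E_a(u)\geq c\|u\|_2^2$ for some $c>0$, which is the case when $\min a$ is large. Extremals are then sought in the completion $\mathcal H$ of $C_c^\infty(\Omega)$ for the norm $\sqrt{E_a}$.

\begin{thm}\label{th:curv}
Let $\Omega$ be a smooth bounded domain of $\rr^3$.

{\rm(i)} If $H\geq0$ on $\partial\Omega$, there exists $B\in\rr$ such that $\mu_a(\Omega)=S_3$ whenever $a\geq B$. The infimum is not achieved if $a>B$ on $\overline\Omega$.

{\rm(ii)} If $H<0$ at some point, then $\mu_a(\Omega)<S_3$ for every $a$. If moreover $E_a$ is coercive, the infimum is achieved and the normalized minimizing sequences are precompact in $\mathcal H$.
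\end{thm}

Part (ii) is the analogue of the theorem of \cite{gr}, and part (i) is its converse. We do not know whether one can always take $B=0$ in (i). Inequalities with a sharp leading constant and an $L^2$ remainder go back to Hebey-Vaugon \cite{hv} and, for Hardy's inequality, to Brezis-Marcus \cite{bm}.

As in \cite{bfl}, Theorem \ref{th:main} follows by duality from a bound on a Green's function. The difficulty is that there is no formula for this function. We replace it by $\sqrt G$, where $G$ is the Green's function of the Laplacian on a domain of $\rr^4$, restricted to $\rr^3$. In Section 2 we show that $1/G$ is a convex function of $(x,|x|^2+t^2)$. The proof adapts the convex envelope method of Alvarez-Lasry-Lions \cite{all}; classical results of this type for convex domains are due to Gabriel \cite{ga} and Borell \cite{bo}. In Section 3 we deduce a lower bound for the gradient of $G$, by a comparison modeled on Ahlfors' proof of the Schwarz lemma \cite{ah}. Sections 4 to 6 contain the proofs of the three theorems. The last two use Druet's solution \cite{dr} of Brezis' conjecture in dimension three, in a form given in the Appendix.

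\section{Convexity of the Green's function in dimension four}

We write $X=(x,t)\in\rr^3\times\rr$ and $P(X)=(x,|X|^2)$. Each $\ell\in\mathcal S$ is extended to $\rr^4$ by $\ell(X)=a+b\cdot x+c|X|^2$. Then $\ell=\tilde\ell\circ P$, where $\tilde\ell(x,T)=a+b\cdot x+cT$ is an arbitrary affine function. Since $|\nabla\ell|^2=Q(\ell)+4c\ell$ and $\Delta\ell=8c$ in $\rr^4$,
\begin{equation}\label{id:ell}
2|\nabla\ell|^2-\ell\Delta\ell=2Q(\ell).
\end{equation}
We fix $\ell_1,\dots,\ell_N\in\mathcal S$ with $Q(\ell_j)=1$ and let
\begin{equation}\label{def:D}
D=\Big\{X\in\rr^4;\ \ell_j(X)>0\hbox{ for all }j,\ \ |X|^2+\sum_j\frac1{\ell_j(X)}<\Lambda\Big\}.
\end{equation}
We assume that $\Lambda$ is a regular value of the function in (\ref{def:D}) and that $\omega:=\{x;\,(x,0)\in D\}$ is not empty. Then $D$ is smooth, bounded and symmetric in $t$, and $\ell_j\geq1/\Lambda$ on $\overline D$. The map $P$ is a homeomorphism from $\{t\geq0\}$ onto $\{T\geq|x|^2\}$, and $\mathcal K:=P(D)$ is convex. In particular $D$ is connected. We let $D^+=D\cap\{t>0\}$, and we denote by
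$$G(X,Y)=|X-Y|^{-2}-\gamma(X,Y)$$
the Dirichlet Green's function of $D$, up to a constant factor. The function $\gamma$ is smooth and positive on $D\times D$.

In this section and the next, we fix $Y=(y,0)$ with $y\in\omega$, and we write $G=G(\cdot,Y)$ and $v=1/G$. The function $v$ is even in $t$ and smooth in $D$, including at $Y$. It tends to $+\infty$ on $\partial D$, and
\begin{equation}\label{eq:v}
v\Delta v=2|\nabla v|^2,\qquad v(X)\geq|X-Y|^2\qquad\hbox{in }D.
\end{equation}

\begin{prop}\label{prop:conv}
We have $v=\tilde v\circ P$ with $\tilde v$ convex on $\mathcal K$. In particular, for every $X_0\in D^+$ there exists $\ell\in\mathcal S$ such that $\ell\leq v$ in $D$ and $\ell(X_0)=v(X_0)$.
\end{prop}

\begin{proof}
Define $\tilde v$ on $\mathcal K$ by $v=\tilde v\circ P$, and extend it by $+\infty$. It is nonnegative and lower semicontinuous on $\rr^4$. Its convex envelope is
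\begin{equation}\label{env}
\tilde v_*(p)=\inf\Big\{\sum_{i=1}^5\mu_i\tilde v(p_i);\ p=\sum_{i=1}^5\mu_ip_i,\ p_i\in\mathcal K,\ \mu_i\geq0,\ \sum_{i=1}^5\mu_i=1\Big\}.
\end{equation}
We let $v_*=\tilde v_*\circ P$.

\step{2.1} We claim that the infimum (\ref{env}) is achieved for $p\in\mathcal K$, that $\tilde v_*$ is lower semicontinuous, and that
\begin{equation}\label{ppty:env}
|X-Y|^2\leq v_*\leq v\hbox{ in }D,\qquad v_*=v\hbox{ on }D\cap\{t=0\}.
\end{equation}
Indeed, take decompositions $p^k=\sum\mu_i^kp_i^k$ with $p^k\to p$. Up to a subsequence, $\mu_i^k\to\mu_i$ and $p_i^k\to p_i$, since $\mathcal K$ is bounded. Then $p=\sum\mu_ip_i$ and $\sum_{\mu_i>0}\mu_i\tilde v(p_i)\leq\liminf\sum\mu_i^k\tilde v(p_i^k)$. This proves the first two assertions. The bounds in (\ref{ppty:env}) hold because $|X-Y|^2$ is an affine function of $P(X)$. The equality holds because the points $P(x,0)$ are extreme points of $\{T\geq|x|^2\}$.

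\step{2.2} Let $\phi$ be of class $C^2$ near $X_0\in D^+$, with $\phi\leq v_*$ and $\phi(X_0)=v_*(X_0)$. We claim that
\begin{equation}\label{visc}
\phi\Delta\phi\leq2|\nabla\phi|^2\quad\hbox{at }X_0.
\end{equation}
Write $\phi=\tilde\phi\circ P$ near $X_0$, $p_0=P(X_0)$ and $v_0=v_*(X_0)>0$. Let $\tilde\ell$ be the affine function tangent to $\tilde\phi$ at $p_0$. Since $\tilde v_*$ is convex, $\tilde\ell\leq\tilde v_*\leq\tilde v$ everywhere. Choose an optimal decomposition $p_0=\sum\mu_ip_i$, keeping only the terms with $\mu_i>0$. Write $p_i=P(X_i)$ with $X_i\in D$, and $v_i=v(X_i)$. Then $\sum\mu_iv_i=v_0$ and $\sum\mu_i(v-\ell)(X_i)=0$. So $v-\ell$ has a zero minimum at each $X_i$. By (\ref{id:ell}) and (\ref{eq:v}), the matrices $B_i=D^2(v-\ell)(X_i)$ satisfy
\begin{equation}\label{Bi}
B_i\geq0,\qquad v_i\tr B_i=2Q(\ell).
\end{equation}

Let $M=D^2\tilde\phi(p_0)$, $J_i=DP(X_i)$ for $i\geq0$, and $E=\{\sum_{i\geq1}\nu_ip_i;\ \sum\nu_i=0\}$. For $\xi_i\in\rr^4$, $\sum\nu_i=0$ and $\tau$ small,
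$$(\tilde\phi-\tilde\ell)\Big(\sum(\mu_i+\tau\nu_i)P(X_i+\tau\xi_i)\Big)\leq\sum(\mu_i+\tau\nu_i)(v-\ell)(X_i+\tau\xi_i).$$
Both sides are $O(\tau^2)$. Writing $M[\xi]=M\xi\cdot\xi$, we get that
\begin{equation}\label{second}
M\Big[\sum\mu_iJ_i\xi_i+\zeta\Big]\leq\sum\mu_iB_i[\xi_i]\quad\hbox{for all }\xi_i\in\rr^4,\ \zeta\in E.
\end{equation}
For $\theta=(b,c)$ and $\theta'=(b',c')$ in $\rr^3\times\rr$, a direct computation gives
$$J_i^T\theta\cdot J_i^T\theta'=b\cdot b'+2c\,\theta'\cdot p_i+2c'\,\theta\cdot p_i.$$
Since $p_i-p_0\in E$, this does not depend on $i\geq0$ when $\theta,\theta'\in E^\perp$. As $J_0$ is invertible, there is a basis $(\theta_\alpha)$ of $E^\perp$ such that the vectors $e_{0\alpha}=J_0^T\theta_\alpha$ are orthonormal. The vectors $e_{i\alpha}=J_i^T\theta_\alpha$ are then orthonormal for each $i$. Moreover $\theta_\beta\cdot J_ie_{i\alpha}=\delta_{\alpha\beta}$, so that $J_ie_{i\alpha}-J_0e_{0\alpha}\in E$. Taking $\xi_i=(v_i/v_0)e_{i\alpha}$ and a suitable $\zeta$ in (\ref{second}), we get that
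$$M[J_0e_{0\alpha}]\leq\sum_i\mu_i\frac{v_i^2}{v_0^2}B_i[e_{i\alpha}].$$
If $e$ is orthogonal to all the $e_{0\alpha}$, then $J_0e\in E$, and (\ref{second}) gives $M[J_0e]\leq0$. Since $D^2(\phi-\ell)(X_0)=J_0^TMJ_0$, summing over an orthonormal basis and using (\ref{Bi}) yields
$$\Delta(\phi-\ell)(X_0)\leq\sum_i\mu_i\frac{v_i^2}{v_0^2}\tr B_i=\frac{2Q(\ell)}{v_0}.$$
As $\phi$ and $\ell$ agree to first order at $X_0$, (\ref{visc}) follows from (\ref{id:ell}).

\step{2.3} We claim that $v_*=v$. Otherwise, for $\eps>0$ small, the function
$$\frac1{v_*}-\Psi,\qquad\Psi=(1+\eps)G+\eps(\Lambda-|X|^2),$$
is positive somewhere. It is upper semicontinuous on $\overline D\setminus\{Y\}$ and negative on $\partial D$, where $v_*=+\infty$. By (\ref{ppty:env}), it is negative on $\{t=0\}$ and tends to $-\infty$ at $Y$. By symmetry, it has a positive maximum $m$ at some $X_0\in D^+$. Step 2.2 applies to $\phi=1/(\Psi+m)$ and gives
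$$-8\eps=\Delta(1/\phi)=\phi^{-3}(2|\nabla\phi|^2-\phi\Delta\phi)\geq0\quad\hbox{at }X_0,$$
a contradiction. So $\tilde v$ is convex. The last assertion follows since $P(D^+)$ is open.
\end{proof}

\section{A strong pointwise estimate}

The following estimate is an equality for the Green's function of a ball centered on $\{t=0\}$, when $\ell_j$ is the function that defines the ball.

\begin{prop}\label{prop:grad}
For $j=1,\dots,N$, we have
\begin{equation}\label{grad}
\frac{|\nabla G|^2}{G^2}+\frac{2\,\partial_tG}{tG}\geq\frac1{\ell_j^2}\quad\hbox{in }D^+.
\end{equation}
\end{prop}

\begin{proof}
We equip $\{t>0\}$ with the hyperbolic metric $g=t^{-2}dX^2$. Its Ricci tensor is $-3g$, and $\Delta_g=t^2\Delta-2t\partial_t$. Hence
\begin{equation}\label{conf}
(\Delta_g+2)(tf)=t^3\Delta f
\end{equation}
for every function $f$. For $\ell\in\mathcal S$, the function $L=\ell/t$ is a linear function on the hyperboloid model, and
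\begin{equation}\label{lin}
\nabla_g^2L=Lg,\qquad|\nabla L|_g^2=L^2+Q(\ell).
\end{equation}
We let $\varphi=-\log(tG)$ and $\kappa=|\nabla\varphi|_g$ in $D^+$. By (\ref{conf}),
\begin{equation}\label{eq:phi}
\Delta_g\varphi=\kappa^2+2,\qquad\hbox{and}\qquad\kappa^2-1=t^2\Big(\frac{|\nabla G|^2}{G^2}+\frac{2\,\partial_tG}{tG}\Big).
\end{equation}

\step{3.1} We claim that $\psi=\log\kappa$ is smooth and nonnegative in $D^+$, and that
\begin{equation}\label{super}
(\Delta_g+2)\psi\leq\beta(\psi),\qquad\hbox{where }\beta(\psi)=e^{2\psi}+2e^{-2\psi}+2\psi-3.
\end{equation}
By Proposition \ref{prop:conv}, $e^\varphi=v/t$ is touched from below at each point by some $\ell/t$. With (\ref{lin}), we get that $\nabla_g^2e^\varphi\geq e^\varphi g$, that is
\begin{equation}\label{hess}
\nabla_g^2\varphi+d\varphi\otimes d\varphi\geq g.
\end{equation}
Taking the trace gives $2\kappa^2+2\geq4$, so $\kappa\geq1$. Choose a $g$-orthonormal frame with $e_1=\nabla_g\varphi/\kappa$. The first row of $\nabla^2_g\varphi$ is $d\kappa$, and we call $\alpha$ its first entry. By (\ref{hess}) and (\ref{eq:phi}), the $3\times3$ block $B$ on $e_1^\perp$ satisfies $B\geq I$ and $\tr B=\kappa^2+2-\alpha$. Therefore $|B|^2\leq2+(\tr B-2)^2$, and
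$$|\nabla_g^2\varphi|_g^2=2|\nabla\kappa|_g^2-\alpha^2+|B|^2\leq2|\nabla\kappa|_g^2+2+\kappa^4-2\alpha\kappa^2.$$
Since $\langle\nabla\varphi,\nabla\Delta_g\varphi\rangle_g=2\alpha\kappa^2$, Bochner's formula yields
$$\tfrac12\Delta_g\kappa^2=|\nabla_g^2\varphi|_g^2+2\alpha\kappa^2-3\kappa^2\leq2|\nabla\kappa|_g^2+\kappa^4-3\kappa^2+2.$$
This reads $\Delta_g\psi\leq\kappa^2-3+2\kappa^{-2}$, which is (\ref{super}).

\step{3.2} Let $L=\ell_j/t$ and $\psi_j=\frac12\log(1+L^{-2})$. We claim that $\psi\geq\psi_j$ in $D^+$. By (\ref{lin}),
$$\Delta_g\psi_j=\frac{1-L^2}{L^2(1+L^2)}=e^{2\psi_j}-3+2e^{-2\psi_j},$$
so that $\psi_j$ satisfies (\ref{super}) with equality. Let $f=(\psi_j-\psi)/t$. Since $\psi\geq0$, we have $f\leq\Lambda^2t/2$. At the points of $\partial D$ where $t>0$, Hopf's lemma shows that $\kappa\to+\infty$, and then $f\to-\infty$. So if $f$ is positive somewhere, it has a positive maximum in $D^+$. The function $\beta$ is strictly increasing on $[0,+\infty)$. At the maximum point, (\ref{conf}) and (\ref{super}) give
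$$0\geq t^3\Delta f\geq\beta(\psi_j)-\beta(\psi)>0,$$
a contradiction. Hence $\kappa^2-1\geq t^2/\ell_j^2$, and (\ref{grad}) follows from (\ref{eq:phi}).
\end{proof}

\section{Duality and proof of Theorem \ref{th:main}}

From now on, $r=|x-y|$ for $x,y\in\rr^3$.

\step{4.1} Let $U(x,y)=G((x,0),(y,0))^{1/2}$ and $V_N=\max_{j\leq N}(4\ell_j^2)^{-1}$ on $\omega$. We claim that for all $y\in\omega$,
\begin{equation}\label{U}
0<U(\cdot,y)\leq\frac1r\quad\hbox{and}\quad(-\Delta-V_N)U(\cdot,y)\geq4\pi\delta_y\hbox{ in }\mathcal D'(\omega).
\end{equation}
The bounds follow from $0<G\leq|X-Y|^{-2}$. Since $G$ is even in $t$ and harmonic, $\partial_tG/t\to\partial_{tt}G=-\Delta_xG$ as $t\to0$, for $x\neq y$. Letting $t\to0$ in (\ref{grad}), we get that
$$-\frac{\Delta_xU}{U}=\frac14\Big(\frac{|\nabla_xG|^2}{G^2}-\frac{2\Delta_xG}{G}\Big)\geq V_N\quad\hbox{in }\omega\setminus\{y\}.$$
Moreover
\begin{equation}\label{exp:U}
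U=\frac1r-\frac{r\gamma}{1+\sqrt{1-r^2\gamma}},
\end{equation}
and the last term is $r$ times a smooth function on $\omega\times\omega$. Its distributional Laplacian is locally integrable. This proves (\ref{U}).

\step{4.2} Let $u\in C_c^\infty(\Omega)$, and let $f\geq0$ be bounded with compact support in $\Omega$. Denoting by $\mathcal E(u)$ the left-hand side of (\ref{main}), we claim that
\begin{equation}\label{dual}
\Big(\int f|u|\,dx\Big)^2\leq\mathcal E(u)\,I(f),\qquad I(f):=\iint\frac{f(x)f(y)}{4\pi|x-y|}\,dx\,dy.
\end{equation}
We may assume that $f\not\equiv0$. We may also assume that the set of functions in (\ref{def:rho}) is not empty, since otherwise (\ref{dual}) is classical. Let $(\ell_j)_{j\geq1}$ be dense in this set, so that $V_N$ increases to $1/(4\rho_\Omega^2)$ on $\Omega$. Fix $N$. By Sard's theorem, we can choose $\Lambda$ in (\ref{def:D}) so large that $\omega$ contains the supports of $u$ and $f$. By (\ref{U}) and (\ref{exp:U}), the function
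$$\phi(x)=\frac1{4\pi}\int U(x,y)f(y)\,dy$$
is positive and $C^1$ in $\omega$, and $-\Delta\phi\geq V_N\phi+f$. Testing with $u^2/\phi$, we get that
$$\int|\nabla u|^2dx\geq\int\nabla\phi\cdot\nabla\frac{u^2}\phi\,dx\geq\int V_Nu^2dx+\int\frac{fu^2}\phi\,dx.$$
Since $\int f\phi\,dx\leq I(f)$, the Cauchy-Schwarz inequality gives (\ref{dual}) with $V_N$ in place of $1/(4\rho_\Omega^2)$. We then let $N\to+\infty$. Note that (\ref{dual}) implies $\mathcal E(u)\geq0$.

\step{4.3} We now prove Theorem \ref{th:main}. Let $f=\min(W,k)|u|^{q-1}$ with $k>0$, and let $m=\int f|u|\,dx$. The Newtonian potential $\phi$ of $f$ satisfies $I(f)=\int f\phi\,dx=\int|\nabla\phi|^2dx$, and (\ref{hyp:W}) extends to $\phi$ by density. H\"older's inequality gives
$$I(f)\leq m^{\frac{q-1}q}\Big(\int W\phi^qdx\Big)^{1/q}\leq m^{\frac{q-1}q}\Big(\frac{I(f)}\mu\Big)^{1/2}.$$
So $I(f)\leq\mu^{-1}m^{2-2/q}$, and (\ref{dual}) yields $\mathcal E(u)\geq\mu\,m^{2/q}$. Letting $k\to+\infty$ proves the second assertion of the theorem. Inequality (\ref{main}) is the case $W=1$, $q=6$. \qed

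\section{Test-functions and proof of Theorem \ref{th:neg}}

\step{5.1} We prove (i). Let $\delta(x)$ be the distance from $x$ to $\mathbb Z^n$, and $\Omega_R=\{\delta>R\}$ with $R<1/6$. By (\ref{def:rho}), $\rho_{\Omega_R}\leq\delta^2/(2R)$. Let $\eta$ be smooth, equal to $0$ on $[0,2]$ and to $1$ on $[3,+\infty)$. The function $w=\eta(\delta/R)$ is smooth and periodic. On a unit cube $\mathcal C$,
$$\int_{\mathcal C}|\nabla w|^2dx=CR^{n-2},\qquad\int_{\mathcal C}\frac{w^2}{\rho_{\Omega_R}^2}\,dx\geq cR^2\int_{3R}^{1/2}s^{n-5}ds,$$
with $C,c>0$ independent of $R$. For $n\geq4$ the ratio of these quantities tends to $0$ with $R$. We fix $R$ so that it is less than $\eps$. If $\chi\in C_c^\infty(\rr^n)\setminus\{0\}$ and $u=w\,\chi(\cdot/L)$, the same ratio for $u$ tends to the ratio for $w$ as $L\to+\infty$. We fix $L$ large, and we take for $\Omega$ a smooth bounded subdomain of $\Omega_R$ containing the support of $u$. Since $\rho_\Omega\leq\rho_{\Omega_R}$, this proves (i).

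\step{5.2} We prove (ii). Here and in the next section we use the cut-off functions
\begin{equation}\label{cut}
\eta_j(s)=\min\Big\{1,\Big(2+\frac{\log s}{\log j}\Big)_+\Big\},\qquad\hbox{for which}\qquad\int_0^\infty s\,\eta_j'(s)^2ds=\frac1{\log j}.
\end{equation}
In $\rr^3$, the harmonic radius is given by $1/\mathfrak r_\Omega(x)=\gamma_\Omega(x,x)$, where $r^{-1}-\gamma_\Omega(x,y)$ is $4\pi$ times the Green's function. It is M\"obius covariant.

Let $|z_1-z_2|=1$, $r_i=|x-z_i|$, $R<1/4$, $\Omega_i=\{r_i>R\}$ and $\Omega=\Omega_1\cap\Omega_2$. We write $k=1/\mathfrak r_\Omega$ and $k_i=1/\mathfrak r_{\Omega_i}=R/(r_i^2-R^2)$. By monotonicity, $k\geq\max(k_1,k_2)$. For fixed $y\neq z_1,z_2$, the formula for the Green's function of $\Omega_i$ shows that $\gamma_{\Omega_i}(\cdot,y)=O(R)$ on the other sphere. The maximum principle then gives $\gamma_{\Omega_1}(\cdot,y)+\gamma_{\Omega_2}(\cdot,y)\leq(1+O(R))\gamma_\Omega(\cdot,y)$. Hence
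\begin{equation}\label{robin}
\liminf_{R\to0}\,k/R\geq r_1^{-2}+r_2^{-2}\quad\hbox{pointwise}.
\end{equation}
The functions $w_i=(1-R^2/r_i^2)^{1/2}$ satisfy $-\Delta w_i=k_i^2w_i$ and $|w_i\nabla w_i|=R^2r_i^{-3}$. So $w=w_1w_2$ satisfies
$$I_R:=\int_\Omega(-w\Delta w-k^2w^2)\,dx=\int_\Omega(k_1^2+k_2^2-k^2)w^2dx+O\Big(R^4\log\frac1R\Big).$$
The last integrand is at most $\min(k_1^2,k_2^2)\leq CR^2(1+|x|)^{-4}$. By (\ref{robin}) and Fatou's lemma, $\limsup R^{-2}I_R\leq-2\int r_1^{-2}r_2^{-2}dx<0$. We fix $R$ with $I_R<0$ and let $\hat w=\eta_j(d)w$. Since $\nabla w=O(|x|^{-3})$ at infinity,
$$\int_\Omega(|\nabla\hat w|^2-k^2\hat w^2)\,dx=\int_\Omega\Big(w^2\eta_j'(d)^2+\eta_j(d)^2(-w\Delta w-k^2w^2)\Big)dx.$$
As $w^2\leq Cd$, this is negative for $j$ large.

Let $\Phi$ be the inversion in the unit sphere centered at $z_1$. The set $\Omega^*=\Phi(\Omega)\cup\{z_1\}$ is a smooth bounded domain. The function $w^*=\hat w\circ\Phi$ is Lipschitz with compact support in $\Omega^*$, and a change of variables gives
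$$\int_{\Omega^*}|x-z_1|^{-2}\big(|\nabla w^*|^2-\mathfrak r_{\Omega^*}^{-2}(w^*)^2\big)dx=\int_\Omega(|\nabla\hat w|^2-k^2\hat w^2)\,dx<0.$$
Assertion (ii) now follows from Proposition \ref{prop:app}, with $a=-\mathfrak r_{\Omega^*}^{-2}$. \qed

\section{The mean curvature and proof of Theorem \ref{th:curv}}

Let $\Omega\subset\rr^3$ be a smooth bounded domain, $x_0\in\partial\Omega$, and $\mathcal O=\Omega\cap B_{r_0}(x_0)$ with $r_0$ small. In $\mathcal O$ we let $\nu=\nabla d$, $A=-D^2d$ and $H=\tr A$. Then $A\nu=0$, and $H$ is a smooth extension of the mean curvature. For $x,y\in\mathcal O$, with $d,\nu,A$ evaluated at $x$, we define
$$h=d-\nu\cdot(x-y),\qquad z=x-y-(d-h)\nu,\qquad\xi=z+(d+h)\nu,\qquad\sigma=|\xi|.$$
Thus $z\perp\nu$, $\xi=x-y+2h\nu$ and $\sigma^2=r^2+4dh$. Derivatives are taken in $x$, and all the estimates are uniform in $x,y\in\mathcal O$. We have
\begin{equation}\label{grads}
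\nabla h=Az,\qquad\nabla\sigma^2=2\xi+4dAz.
\end{equation}
Taylor's formula gives $h=d(y)+O(r^2)$. Hence, for $r_0$ small, $\sigma$ is comparable to $r+d+d(y)$.

\step{6.1} We let
$$Z_0=-\frac\nu{2d}+\frac\xi{\sigma^2},\qquad Z_1=\frac{2d}{\sigma^4}\big(A[z]z-|z|^2Az\big),\qquad Z=Z_0+Z_1,$$
and $\theta=(|z|^2+h^2-d^2)/\sigma^2$, which is bounded. We claim that for every Lipschitz function $w$ with compact support in $\mathcal O$,
\begin{equation}\label{identity}
\int\Big(|\nabla w|^2-\frac{w^2}{4d^2}\Big)\frac{dx}{r^2}=\int\Big(|\nabla w+wZ|^2+\Big(\frac{H\theta^2}{2d}+O(1)\Big)w^2\Big)\frac{dx}{r^2}.
\end{equation}
The field $Z$ is smooth in $\mathcal O$ and vanishes at $y$. Integrating by parts, we get that
$$\int|\nabla w+wZ|^2\frac{dx}{r^2}=\int\big(|\nabla w|^2-\mathcal R(Z)w^2\big)\frac{dx}{r^2},\qquad\mathcal R(Z):=\dv Z-\frac{2(x-y)\cdot Z}{r^2}-|Z|^2.$$
Using (\ref{grads}), we compute
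$$\dv Z_0=\frac1{2d^2}+\frac H{2d}+\frac{1-2hH}{\sigma^2}-\frac{4dA[z]}{\sigma^4},$$
$$\frac{2(x-y)\cdot Z_0}{r^2}=\frac{d+h}{d\sigma^2},\qquad|Z_0|^2=\frac1{4d^2}-\frac h{d\sigma^2}.$$
It follows that
$$\mathcal R(Z_0)=\frac1{4d^2}+\frac{Hr^2}{2d\sigma^2}-\frac{4dA[z]}{\sigma^4}.$$
The field $Z_1$ is bounded. It is orthogonal to $z$ and $\nu$, hence to $x-y$, $\xi$ and $Z_0$. Since $Dz=I-\nu\otimes\nu+O(r)$, we have
$$\dv\big(A[z]z-|z|^2Az\big)=2A[z]-H|z|^2+O(r^3).$$
By (\ref{grads}) and orthogonality, differentiating the factor $2d\sigma^{-4}$ contributes $O(d^2r^4\sigma^{-6})=O(1)$ to $\dv Z_1$. Therefore
$$\mathcal R(Z)=\mathcal R(Z_0)+\dv Z_1-|Z_1|^2=\frac1{4d^2}+H\,\frac{r^2\sigma^2-4d^2|z|^2}{2d\sigma^4}+O(1).$$
Finally $r^2\sigma^2=(|z|^2+(d-h)^2)(|z|^2+(d+h)^2)=\sigma^4\theta^2+4d^2|z|^2$. This proves (\ref{identity}).

\step{6.2} We prove (i). If $H\geq0$ on $\partial\Omega$, then $H\geq-Cd$ in $\mathcal O$. By (\ref{identity}) and Proposition \ref{prop:app}, there is a constant $\lambda$ such that $E_\lambda(u)\geq S_3\|u\|_6^2$ for all $u\in C_c^\infty(\mathcal O)$. By the Sobolev inequality, the same is true on any open set that is relatively compact in $\Omega$. We cover $\Omega$ by finitely many sets of these two kinds, and we take a subordinate family $\chi_i\in C^\infty(\overline\Omega)$ with $\sum\chi_i^2=1$. For $\lambda$ large and $u\in C_c^\infty(\Omega)$,
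$$S_3\|u\|_6^2\leq S_3\sum_i\|\chi_iu\|_6^2\leq\sum_iE_\lambda(\chi_iu)=E_\lambda(u)+\int_\Omega\sum_i|\nabla\chi_i|^2u^2dx\leq E_B(u),$$
with $B=\lambda+\max\sum|\nabla\chi_i|^2$. If $a>B$ on $\overline\Omega$, then $E_a(u)\geq S_3\|u\|_6^2+c\|u\|_2^2$ with $c>0$, and there is no extremal.

\step{6.3} Assume that $H(x_0)<0$. We claim that $\mu_a(\Omega)<S_3$. We may assume that $a$ is a constant $\lambda$ and that $H\leq-2c_0<0$ in $\mathcal O$. Let $y=x_0+\eps\nu(x_0)$. Let $\chi\in C_c^\infty(B_{r_0}(x_0))$ be equal to $1$ near $x_0$, and let $w=\chi\,\eta_j(d)\sqrt d/\sigma$, with $\eta_j$ as in (\ref{cut}). By (\ref{grads}), $\nabla\log(\sqrt d/\sigma)=-Z+O(1)$. We insert $w$ in (\ref{identity}) and let $j\to+\infty$. The terms containing $\eta_j'$ tend to $0$ by (\ref{cut}), and we get that
$$\limsup_{j\to+\infty}\int\Big(|\nabla w|^2-\frac{w^2}{4d^2}+\lambda w^2\Big)\frac{dx}{r^2}\leq C\int_{\mathcal O}\frac{d}{r^2\sigma^2}\,dx-c_0\int_{\mathcal O}\frac{\chi^2\theta^2}{r^2\sigma^2}\,dx,$$
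with $C$ independent of $\eps$. The first integral on the right is $O(\log\frac1\eps)$. In the second we set $x=x_0+\eps x'$. After multiplication by $\eps^4$, the integrand converges pointwise to the same expression for a half-space, in which $h\equiv1$. This limit is positive almost everywhere. By Fatou's lemma, the second integral is at least $c/\eps$ for some $c>0$. So the left-hand side is negative for $\eps$ small, and the claim follows from Proposition \ref{prop:app}.

\step{6.4} We claim that for every $\eps>0$ there exists $C_\eps$ such that
\begin{equation}\label{almost}
(S_3-\eps)\|u\|_6^2\leq E_0(u)+C_\eps\|u\|_2^2\quad\hbox{for all }u\in C_c^\infty(\Omega).
\end{equation}
Given $k>0$, let $\phi$ be smooth and positive in $\Omega$, equal to $\sqrt d\,e^{-k'd}$ near $\partial\Omega$, with $k'=k+\max_{\partial\Omega}|H|$. Near $\partial\Omega$ we have $-\Delta\phi/\phi=\frac1{4d^2}+\frac{k'+H/2}d+O(1)$. Integrating by parts, we get that
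\begin{equation}\label{gs}
\int_\Omega\phi^2\Big|\nabla\frac u\phi\Big|^2dx+k\int_\Omega\frac{u^2}d\,dx\leq E_0(u)+C_k\|u\|_2^2.
\end{equation}
On the other hand, Theorem \ref{th:main} and (\ref{ext}) give $S_3\|u\|_6^2\leq E_0(u)+\frac1{4R}\int_\Omega d^{-1}u^2dx$. Taking $k$ large proves (\ref{almost}).

\step{6.5} We complete the proof of (ii). Assume that $E_a$ is coercive. It is the form of a semibounded symmetric operator, so $\mathcal H$ is a subspace of $L^2(\Omega)$. By (\ref{almost}) and (\ref{gs}), $\mathcal H$ embeds in $L^6(\Omega)$ and in $H^1_{loc}(\Omega)$, hence compactly in $L^2(\Omega)$. In particular $\mu:=\mu_a(\Omega)\in(0,S_3)$.

Let $(u_j)$ be a minimizing sequence with $\|u_j\|_6=1$. Up to a subsequence, $u_j\to u$ weakly in $\mathcal H$, strongly in $L^2(\Omega)$ and almost everywhere. Let $\alpha=\|u\|_6^6$. By the Brezis-Lieb lemma \cite{bl}, $\|u_j-u\|_6^6\to1-\alpha$. With (\ref{almost}), we get that
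$$\mu=E_a(u)+\lim_{j\to+\infty}E_a(u_j-u)\geq\mu\,\alpha^{1/3}+S_3(1-\alpha)^{1/3}.$$
Since $0<\mu<S_3$, this forces $\alpha=1$ and $E_a(u_j-u)\to0$. \qed

\section{Appendix: A criterion for the sharp Sobolev inequality}

We use the following theorem of Druet \cite{dr}. Let $\omega\subset\rr^3$ be a smooth bounded domain, and let $a\in C^\infty(\overline\omega)$ be such that $-\Delta+a$ is coercive. Write its Dirichlet Green's function as $4\pi G_a(x,y)=r^{-1}+m(y)+o(1)$ when $x\to y$. Then $\int(|\nabla u|^2+au^2)\,dx\geq S_3\|u\|_6^2$ for all $u\in C_c^\infty(\omega)$ if and only if $m\leq0$ in $\omega$.

\begin{prop}\label{prop:app}
Let $\mathcal O$ be a connected open subset of $\rr^3$ and $a\in C^\infty(\mathcal O)$. The following assertions are equivalent:

{\rm(a)} $\int(|\nabla u|^2+au^2)\,dx\geq S_3\|u\|_6^2$ for all $u\in C_c^\infty(\mathcal O)$.

{\rm(b)} $\int r^{-2}(|\nabla w|^2+aw^2)\,dx\geq0$ for all $y\in\mathcal O$ and all Lipschitz functions $w$ with compact support in $\mathcal O$.
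\end{prop}

\begin{proof}
Each assertion implies that $-\Delta+a\geq0$. For (b), take $w=ru$ with $u$ vanishing near $y$, and use that points have zero capacity. Each assertion holds for $a$ if and only if it holds for $a+\eps$ for all $\eps>0$. So we may assume that $-\Delta+a$ is coercive on every smooth domain $\omega\subset\subset\mathcal O$.

Fix such an $\omega$ and $y\in\omega$. By elliptic regularity, $4\pi G_a(\cdot,y)-r^{-1}-\frac12a(y)r$ is $C^1$ on $\overline\omega$. Hence $w_0=4\pi rG_a(\cdot,y)$ is Lipschitz, with $w_0(y)=1$ and $\partial_rw_0=m(y)+O(r)$. Moreover $\dv(r^{-2}\nabla w_0)=ar^{-2}w_0$ in $\omega\setminus\{y\}$. We test this equation with $w^2/w_0$ outside a small ball centered at $y$, and we let the radius tend to $0$. This gives
$$\int_\omega(|\nabla w|^2+aw^2)\frac{dx}{r^2}=\int_\omega w_0^2\Big|\nabla\frac w{w_0}\Big|^2\frac{dx}{r^2}-4\pi m(y)w(y)^2,$$
both for $w$ Lipschitz with compact support in $\omega$ and for $w=w_0$. Thus (b) holds if and only if $m\leq0$ for every $\omega$. By Druet's theorem, this is equivalent to (a).
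\end{proof}

\end{document}
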